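\documentclass[11pt,reqno]{amsart}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[colorlinks=true,linkcolor=black,citecolor=black]{hyperref}

\newtheorem{alphatheorem}{Theorem}
\renewcommand{\thealphatheorem}{\Alph{alphatheorem}}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\numberwithin{equation}{section}

\newcommand{\Z}{\mathbb Z}
\newcommand{\N}{\mathbb N}
\newcommand{\Q}{\mathbb Q}
\newcommand{\kk}{\Bbbk}
\newcommand{\FF}{\mathbb F}
\newcommand{\OO}{\mathcal O}
\newcommand{\U}{\mathrm U}
\newcommand{\Ui}{\mathrm U^\imath}
\newcommand{\UUi}{\mathfrak U^\imath}
\newcommand{\cA}{\mathbf A}
\newcommand{\cT}{\mathbf T}
\newcommand{\cQ}{\mathbf Q}
\newcommand{\cH}{\mathbf H}
\newcommand{\cR}{\mathcal R}
\newcommand{\cK}{\mathcal K}
\newcommand{\cG}{\mathcal G}
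\newcommand{\cF}{\mathcal F}
\newcommand{\sR}{\mathsf R}
\newcommand{\sK}{\mathsf K}
\newcommand{\LL}{\mathbb L}
\newcommand{\one}{\mathbf 1}
\newcommand{\bi}{{\boldsymbol i}}
\newcommand{\bj}{{\boldsymbol j}}
\newcommand{\br}{{\boldsymbol r}}
\newcommand{\bs}{{\boldsymbol s}}
\newcommand{\bla}{{\boldsymbol\lambda}}
\DeclareMathOperator{\Hom}{Hom}
\DeclareMathOperator{\RHom}{RHom}
\DeclareMathOperator{\End}{End}
\DeclareMathOperator{\Ext}{Ext}
\DeclareMathOperator{\rank}{rank}
\DeclareMathOperator{\wt}{wt}

\title[Ringel duality and the $K$-matrix]{Ringel duality categorifies the universal $K$-matrix}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
For every quasi-split quantum symmetric pair of type ADE, we lift the action of the braid groupoid of type B on tensor products of irreducible representations to an action by derived equivalences. These equivalences commute with the 2-iquantum group, induce the $R$-matrices and the universal $K$-matrix on Grothendieck groups, and satisfy the reflection equation. The longest element acts by Ringel duality.
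\end{abstract}

\maketitle
\tableofcontents

\section{Introduction}

The $R$-matrix of a quantum group $\U$ makes braids act on tensor products of its representations. A quantum symmetric pair $(\U,\Ui)$ in the sense of Letzter \cite{Let} comes with one more operator, the \emph{universal $K$-matrix} of Bao--Wang \cite{BW1} and Balagovi\'c--Kolb \cite{BK}. It acts on the first tensor factor, commutes with the iquantum group $\Ui$, and solves the \emph{reflection equation} $\sK\sR\sK\sR=\sR\sK\sR\sK$. In this way, braids of type A are replaced by braids of type B; see \cite{Kol}.

The $R$-matrix was categorified by Webster \cite{Web1}. Categorifications of iquantum groups are more recent. After the first examples in \cite{BSWW}, the split rank one case was settled by Brundan, Wang and Webster \cite{BWW1} using the nil-Brauer category. This led them to the \emph{2-iquantum groups} $\UUi$ of \cite{BWW2}, which cover all symmetric quasi-split types. In this article, we categorify the $K$-matrix and the reflection equation.

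Fix a Cartan matrix of finite type ADE, not necessarily connected, and a diagram involution $\tau$. For a dominant weight $\lambda$, let $V(\lambda)$ be the irreducible $\U$-module of highest weight $\lambda$, and put $\lambda':=-\tau w_0\lambda$. The $K$-matrix is an isomorphism of $\Ui$-modules $\sK:V(\lambda')\to V(\lambda)$; our normalizations are fixed in Section~\ref{s2}. To a tuple $\bla=(\lambda_1,\dots,\lambda_n)$ of dominant weights, we attach a finite-dimensional graded algebra $A(\bla)$, the \emph{itensor product algebra}. It is defined by adding red strings to the diagrams of $\UUi$, and $\UUi$ acts on its module category. Write $D(\bla)$ for the bounded derived category of finite-dimensional graded $A(\bla)$-modules. The Weyl group of type $\mathrm B_n$ acts on tuples: $s_0$ replaces $\lambda_1$ by $\lambda_1'$, and $s_k$ interchanges $\lambda_k$ and $\lambda_{k+1}$ for $1\le k<n$.

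\begin{alphatheorem}\label{A}
There is an isomorphism of $\Ui$-modules
\[
\Q(q)\otimes_{\Z[q,q^{-1}]}K_0(A(\bla))\cong V(\lambda_1)\otimes\cdots\otimes V(\lambda_n),
\]
and there are bimodules defining equivalences of triangulated categories
\[
\cK:D(\bla)\xrightarrow{\sim}D(s_0\bla),\qquad
\cR_k:D(\bla)\xrightarrow{\sim}D(s_k\bla)\quad(1\le k<n).
\]
These commute with the action of $\UUi$. On Grothendieck groups, $\cK$ induces the $K$-matrix on the first factor, and $\cR_k$ induces the $R$-matrix on the $k$th and $(k+1)$th factors.
\end{alphatheorem}

Our main result is that these functors satisfy the braid relations of type B.

\begin{alphatheorem}\label{B}
There are $\UUi$-equivariant isomorphisms of functors
\begin{align*}
\cK\cR_1\cK\cR_1&\cong\cR_1\cK\cR_1\cK,&
\cK\cR_k&\cong\cR_k\cK\quad(k\ge2),\\
\cR_k\cR_{k+1}\cR_k&\cong\cR_{k+1}\cR_k\cR_{k+1},&
\cR_j\cR_k&\cong\cR_k\cR_j\quad(|j-k|\ge2).
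\end{align*}
\end{alphatheorem}

In particular, when $\lambda=\lambda'$, the braid group of type $\mathrm B_n$ acts on $D(\lambda,\dots,\lambda)$. This is an action up to isomorphism; we do not discuss higher coherence. In the split rank one case, we obtain such an action on a nil-Brauer categorification of any tensor power of any $V(\lambda)$.

The functor $\cK$ comes from tilting theory. The algebra $A(\bla)$ has \emph{standard modules}, which lift pure tensors. By a \emph{tilting module} we mean a summand of a module $T$ that is filtered by standard modules and has $\Ext^{>0}(\Delta,T)=0$ for all standard modules $\Delta$. The \emph{Ringel dual} is the endomorphism algebra of an additive generator of the category of tilting modules.

\begin{alphatheorem}\label{C}
The Ringel dual of $A(\lambda_1,\dots,\lambda_n)$ is graded Morita equivalent to $A(\lambda_1',\dots,\lambda_n')$. The positive lift of the longest element of the Weyl group of type $\mathrm B_n$ takes projective modules to tilting modules.
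\end{alphatheorem}

Two special situations were understood before. In quasi-split type AIII, the $K$-matrix on tensor powers of the natural representation is a generator of a Hecke algebra of type B, so it is lifted by familiar functors on category $\mathcal O$ for classical Lie algebras; see \cite{BW1,ES}. Theorem~\ref{C} is modeled on Soergel's Ringel self-duality of category $\mathcal O$ \cite{Soe}. In the split rank one case, Brundan, Song and Wang \cite{BSoW} have constructed derived equivalences which lift the relative braid group symmetry. Those are given by complexes of 1-morphisms, and the reflection equation plays no role there. Relatives of our algebras for $n=1$, namely, cyclotomic quotients in rank one and in type AIII, are studied in \cite{BBE,BSoW,BSaW,GRS}.

The proofs rest on the basis theorem of \cite{BWW2} and the categorification of $V(\lambda)$ in \cite{KK}. Several ideas are borrowed. Red strings, the braiding bimodules, and the use of tilting modules to prove their invertibility come from \cite{Web1}. Treating red strings as new vertices of the quiver is the well-known framing construction, used recently in \cite{FH}. Lemma~\ref{three} extends the short exact sequence of standardization functors in \cite[Sec.~5]{BWW1}. Finally, we obtain lower bounds by deformation, as in \cite{Web2}: the $k$th red string is placed at a point $z_k$, and $\cK$ moves the first one from $z_1$ to $-z_1$.

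The key step is Theorem~\ref{bounce}. It says that carrying the outermost red string to the wall, applying $\cK$, and carrying it back again replaces a highest weight vector by a lowest weight vector and does nothing else. Both the invertibility of $\cR_k$ and the reflection equation are deduced from this.

\medskip
\noindent\emph{General conventions.}
The ground field $\kk$ is algebraically closed of characteristic different from 2. Diagrams are read from bottom to top. A \emph{module} over a graded category is a contravariant graded functor, and covariant ones are called \emph{left modules}. Unlike in \cite{BWW1}, $q$ is the \emph{downward} grading shift, and $\dim_qV:=\sum_d(\dim V_d)q^{-d}$.

We fix $n$ and let $\OO:=\kk[z_1,\dots,z_n]$ with $\deg z_k=2$. Let $\FF$ be an algebraic closure of its fraction field. The word \emph{generically} means after extending scalars to $\FF$ and forgetting the grading. For a graded free $\OO$-module $L$, put $\rank_qL:=\dim_q(L\otimes_\OO\kk)$. We use two elementary facts repeatedly.
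\begin{itemize}
\item[(O1)] An $\OO$-module with $c$ generators and generic rank $\geq c$ is free on these generators.
\item[(O2)] A degree zero map between graded free $\OO$-modules of the same finite graded rank is an isomorphism if it is generically injective or generically surjective.
\end{itemize}

\section{\texorpdfstring{$R$-matrices and $K$-matrices}{R-matrices and K-matrices}}\label{s2}

This section collects what we need at the level of Grothendieck groups.

\subsection{Quantum symmetric pairs}
Let $(a_{i,j})_{i,j\in I}$ be the Cartan matrix and $X$ be its weight lattice, with simple roots $\alpha_i$, simple coroots $h_i$, and symmetric form satisfying $(\alpha_i,\mu)=h_i(\mu)$. The group of \emph{iweights} is $X^\imath:=X/(1+\tau)X$. For $\kappa\in X^\imath$, the integer $\kappa_i:=(h_i-h_{\tau i})(\kappa)$ is well defined. Choose integers $\varsigma_i$, non-negative when $i\ne\tau i$, with $\varsigma_i+\varsigma_{\tau i}=-a_{i,\tau i}$ for all $i$.

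Our conventions for $\U$ and its comultiplication are those of \cite{Lus}. The iquantum group $\Ui$ is generated by the elements $k_ik_{\tau i}^{-1}$ and
\[
b_i:=f_i+\check e_i,\qquad\text{where}\quad\check e_i:=q^{\varsigma_i}e_{\tau i}k_i^{-1}.
\]
On a tensor product,
\begin{equation}\label{coact}
b_i(x\otimes y)=k_{\tau i}k_i^{-1}x\otimes\check e_iy+b_ix\otimes k_i^{-1}y+x\otimes f_iy.
\end{equation}
Let $\rho$ be the linear anti-involution of $\U$ that fixes each $k_i$ and sends $f_i$ to $q^{-1}e_ik_i^{-1}$. Then
\begin{equation}\label{rho}
\rho(b_i)=q^{1+\varsigma_i}k_{\tau i}k_i^{-1}b_{\tau i}.
\end{equation}

Let $\eta_\lambda$ and $\eta_\lambda^-$ be the canonical basis vectors of $V(\lambda)$ of highest and lowest weight. There is a non-degenerate symmetric form on $V(\lambda)$ with $(\eta_\lambda,\eta_\lambda)=1$ and $(ux,y)=(x,\rho(u)y)$. The product form on $V(\bla):=V(\lambda_1)\otimes\cdots\otimes V(\lambda_n)$ has the same adjunction property.

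A \emph{monomial vector} in $V(\bla)$ is one obtained from $1\in\Q(q)$ by a sequence of operations, each of which either applies some $b_i$ or tensors on the right with the next $\eta_{\lambda_k}$. Monomial vectors span $V(\bla)$, by \eqref{coact} and induction on the weight of the last factor. Let $\psi$ be Lusztig's bar involution of $V(\bla)$ \cite[Sec.~27.3]{Lus}. Let $\psi^\imath:=\Upsilon\circ\psi$, where the quasi $K$-matrix $\Upsilon$ lies in a completion of $\U^+$; see \cite{BK,BW2}. This anti-linear map commutes with every $b_i$ and with $-\otimes\eta_\lambda$, so it fixes the monomial vectors. We set
\[
\langle x,y\rangle:=(\psi^\imath(x),y).
\]

\subsection{The two operators}
Let $\Theta$ be the quasi $R$-matrix, which lies in a completion of $\U^-\otimes\U^+$. By \cite[Th.~32.1.5]{Lus}, there is a $\U$-module isomorphism $\sR:V(\lambda)\otimes V(\mu)\to V(\mu)\otimes V(\lambda)$ with $\sR^{-1}(y\otimes x)=q^{(\lambda,\mu)-(\wt x,\wt y)}\Theta(x\otimes y)$. Hence,
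\begin{equation}\label{Rext}
\sR(x\otimes y)=q^{(\wt x,\wt y)-(\lambda,\mu)}\,y\otimes x
\qquad\text{if $x=\eta^-_\lambda$ or $y=\eta_\mu$.}
\end{equation}
The resulting maps $\sR_k:V(\bla)\to V(s_k\bla)$ satisfy the braid relations. They therefore define $\sR_\sigma$ for any permutation $\sigma$.

\begin{lemma}\label{isometry}
Each $\sR_k$ preserves $\langle\cdot,\cdot\rangle$.
\end{lemma}

\begin{proof}
The adjoint of $\sR$ for $(\cdot,\cdot)$ is $\U$-linear. By triangularity of $\Theta$, it agrees with $\sR$ on the vector $\eta_\mu^-\otimes\eta_\lambda$, which generates $V(\mu)\otimes V(\lambda)$. So $\sR_k$ is self-adjoint. The identity $\Theta\overline\Theta=1$ and the associativity of the construction of $\psi$ give $\sR_k\psi\sR_k=\psi$. As $\sR_k$ commutes with $\Upsilon$, we get $\sR_k\psi^\imath\sR_k=\psi^\imath$, and the lemma follows.
\end{proof}

\begin{lemma}\label{omega}
There is an anti-linear bijection $\Omega:V(\lambda')\to V(\lambda)$ which commutes with every $b_i$, sends $\eta_{\lambda'}$ to $\eta^-_\lambda$, and sends the $\mu$-weight space to the $(-\tau\mu)$-weight space. Consequently, $\sK:=\Omega\circ\psi^\imath$ is the unique $\Ui$-module isomorphism $V(\lambda')\to V(\lambda)$ with $\sK(\eta_{\lambda'})=\eta_\lambda^-$.
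\end{lemma}

\begin{proof}
The algebra $\U$ is generated by $f_i,\check e_i,k_i^{\pm1}$. The relations are the weight relations, the quantum Serre relations for the $f_i$ and for the $\check e_i$, and
\[
\check e_if_j-q^{a_{i,j}}f_j\check e_i=\delta_{\tau i,j}\,q^{\varsigma_i+a_{i,j}}\,\frac{k_j-k_j^{-1}}{q-q^{-1}}\,k_i^{-1}.
\]
Since $\varsigma_i+\varsigma_{\tau i}=-a_{i,\tau i}$, they are preserved by the anti-linear assignment $f_i\leftrightarrow\check e_i$, $k_i\mapsto k_{\tau i}$. Twisting $V(\lambda)$ by this automorphism makes $\eta_\lambda^-$ into a highest weight vector of weight $\lambda'$. This gives $\Omega$. Uniqueness of $\sK$ holds because monomial vectors span.
\end{proof}

The universal $K$-matrix of \cite{BK} is a $\Ui$-module isomorphism $V(\lambda)\to V(\lambda')$. It is the product of $\Upsilon$, a weight function, and the braid operator $T_{w_0}^{-1}$, so it sends $\eta^-_\lambda$ to a highest weight vector. By Lemma~\ref{omega}, it is a scalar multiple of $\sK^{-1}$. Thus our $\sK$ and $\sR$ are both rescaled inverses of the operators in \cite{BK,Lus}.

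\subsection{Cyclotomic quiver Hecke categories}\label{cyc}
Let $\cH^\lambda=\bigoplus_{d\geq0}\cH^\lambda_d$ be the cyclotomic quiver Hecke category over $\kk$, for the parameters in (U2) below. Its objects are the words $\bi\in I^d$, and the cyclotomic relation is imposed on the rightmost string. Let $N(\bi)$ be the module represented by $\bi$. Let $F_i$ be the functor that adds a string of color $i$ on the left, and $E_i$ be its right adjoint.

By \cite{KK}, morphism spaces in $\cH^\lambda$ are finite dimensional, and $E_i$ and $F_i$ preserve finitely generated projectives. The split Grothendieck group is Lusztig's integral form of $V(\lambda)$, on which $F_i$ and $E_i$ act as $f_i$ and $\rho(f_i)$. Also $\dim_q\Hom(N(\bi),N)=([N(\bi)],[N])$.

Let $d(\lambda)$ be the height of $\lambda-w_0\lambda$. Then $\cH^\lambda_d=0$ for $d>d(\lambda)$. Applying divided powers gives a projective module $N^-$ with class $\eta^-_\lambda$. This vector has norm 1, so $\End(N^-)=\kk$, and $\cH^\lambda_{d(\lambda)}$ is Morita equivalent to $\kk$.

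\section{Itensor product categories}\label{s3}

We first list the properties of $\UUi$ that will be used, and then adjoin red strings.

\subsection{The 2-iquantum group}
The 2-category $\UUi$ of \cite{BWW2} is defined for any symmetric generalized Cartan matrix with an involution. We always use the geometric parameters from that paper. The objects are the iweights. The 1-morphisms are words $B_\bi$ in letters $B_i:\kappa\to\kappa-\alpha_i$. A string diagram is \emph{reduced} if it has no closed strings, no string crosses itself, and no two strings cross twice. The following are contained in the definition, the non-degeneracy theorem, and the construction of graded triangular bases in \cite{BWW2}.
\begin{itemize}
\item[(U1)] The 2-morphisms are generated by dots $x$ of degree 2, crossings $B_iB_j\to B_jB_i$ of degree $-a_{i,j}$, cups $\one_\kappa\to B_{\tau i}B_i\one_\kappa$ and caps $B_{\tau i}B_i\one_\kappa\to\one_\kappa$ of degree $1+\varsigma_i-\kappa_i$, and bubbles. Cups and caps satisfy the zig-zag identities. An isotopy multiplies a diagram by a non-zero scalar, and a dot changes sign when it passes through a cup or cap.
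\item[(U2)] The quiver Hecke relations, with parameters $Q_{i,j}(x,y)=\pm(x-y)^{-a_{i,j}}$ for $i\neq j$, hold up to 2-morphisms that factor through shorter words.
\item[(U3)] $\End(\one_\kappa)$ is a connected graded algebra, generated by the coefficients of the bubble series $O_i(u)=u^{\varsigma_i-\kappa_i}+(\text{lower powers of }u)$. On the two sides of a string of color $j$ with dot $x$,
\[
O_i(u)^{\mathrm{left}}=(u-x)^{a_{i,j}}(u+x)^{-a_{\tau i,j}}\,O_i(u)^{\mathrm{right}}.
\]
When $\kappa=0$, every dotted circle is zero or has positive degree.
\item[(U4)] Choose a reduced diagram for each color-compatible matching of the boundary points, and a point on each of its strings. Adding dots at these points in all possible ways gives a basis for the 2-morphism space over the algebra $\End(\one_\kappa)$ of the rightmost region. Changing the choices changes a basis element by a non-zero scalar and by diagrams with fewer crossings.
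\item[(U5)] For words of length $d$, the quotient by the 2-morphisms that factor through shorter words is the quiver Hecke category tensored with $\End(\one_\kappa)$.
\end{itemize}
This list is unchanged by reflection in a horizontal axis. Hence, each result about modules below has a \emph{mirror image} for left modules.

\subsection{Red strings}
Fix $\lambda_1,\dots,\lambda_n$. Introduce \emph{red letters} $r_k,r_k'$ $(1\le k\le n)$, with $r_k'':=r_k$, and set
\[
\lambda(r_k):=\lambda_k,\quad z(r_k):=z_k,\qquad\lambda(r_k'):=\lambda_k',\quad z(r_k'):=-z_k.
\]
A \emph{frame} is a sequence $\br=(a_1,\dots,a_m)$ of red letters with distinct indices $k$. A \emph{word} is a sequence of black letters $B_i$ and red letters, in which the red letters read from right to left form a frame. A word $v$ with frame $\br$ determines a monomial vector $[v]\in V(\br):=V(\lambda(a_1))\otimes\cdots\otimes V(\lambda(a_m))$ by the rules
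\[
[\varnothing]:=1,\qquad[B_iv]:=b_i[v],\qquad[av]:=[v]\otimes\eta_{\lambda(a)}.
\]

Enlarge the quiver by two vertices $a,\tau a$ for each red letter $a$, with $h_i(\lambda(a))$ arrows $i\to a$ and the same number of arrows $\tau a\to\tau i$. Choose a realization with linearly independent simple roots, and form the associated 2-iquantum group $\widetilde{\mathfrak U}^\imath$. We identify the letter $a$ with $B_a$. The coroots $h_i$ $(i\in I)$ define a projection from the enlarged lattice to $X$ that sends $\alpha_a$ to $-\lambda(a)$. We use it to label regions by elements of $X^\imath$.

The black strings of $\widetilde{\mathfrak U}^\imath$ then obey the relations of $\UUi$, except that for $i\ne\tau i$ the leading scalars of the bubbles of colors $i$ and $\tau i$ are multiplied by mutually inverse constants. Each red string on the right contributes a factor to these constants, which we may take to depend only on its weight. We remove them by rescaling one of the two adjunctions between $B_i$ and $B_{\tau i}$.

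\begin{definition}\label{defA}
Let $\cT$ be the following graded $\OO$-linear category. Its objects are the words, with the rightmost region (the \emph{wall}) labeled by $0$. Its morphisms are generated by the black generators and by crossings involving red strings. Its relations are those defining relations of $\widetilde{\mathfrak U}^\imath$ that involve no red cup, cap or bubble, with a dot on a red string $a$ replaced by the scalar $z(a)$.

Let $\cA$ be the quotient of $\cT$ by the positive degree bubbles at the wall and by the identity morphisms of all words that end in a black letter. The \emph{itensor product category} $\cA(\br)$ is the full subcategory of $\cA$ on the words with frame $\br$.
\end{definition}

We write $\cA(v,w)$ for the space of morphisms from $v$ to $w$.

\begin{lemma}\label{basis}
The statements (U4) and (U5) hold for $\cT$, with scalars extended to $\OO$ and dots on black strings only. If the relative order of some pairs of red letters is prescribed, then the corresponding full subcategory of $\cT$ is presented by the generators and relations in which these pairs do not cross.
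\end{lemma}

\begin{proof}
Diagrams are straightened by isotopies of black strings, removal of empty curls and bigons, triple point moves, dot slides and bubble slides. None of these needs a critical point on a red string, and none makes two disjoint red strings cross. So the proposed basis spans, also in the category presented as in the second sentence.

In $\widetilde{\mathfrak U}^\imath$, the dots on red strings commute with all morphisms between words. By (U4), morphism spaces are free over the polynomial algebra that they generate. Specializing these dots to the $z(a)$ gives a category which receives a functor from $\cT$, and in which the proposed basis is linearly independent. The same functor transfers (U5).
\end{proof}

Let $S$ be the set of letters in a frame. Consider the quiver Hecke category of the enlarged quiver over $\OO$, on the words with red letters $S$ and $d$ black letters, with red dots equal to the $z(a)$. Let $\cQ_d^S$ be its quotient by the words that end in a black letter.

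\begin{lemma}\label{wall}
The second sentence of Lemma~\ref{basis} holds for $\cA$ as well. For words with red letters $S$ and $d$ black letters, the quotient of $\cA$ by the morphisms that factor through words with fewer black letters is $\cQ_d^S$. In particular, $\cA(\varnothing,\varnothing)=\OO$.
\end{lemma}

\begin{proof}
Consider a morphism $v\to uB_i\to w$ in $\cT$. By the zig-zag identity, it is the composite of the cup $v\to vB_{\tau i}B_i$ and some $D:vB_{\tau i}B_i\to w$. The intermediate word now has the same frame as $v$, which proves the first assertion.

By (U5), it remains to show that the image of such a composite in $\cQ^S_d$ is zero. We may assume that $D$ is a dotted reduced diagram, which we are free to choose for each matching. If the last two bottom points are matched, we obtain a dotted circle at the wall, which vanishes by (U3). If the strings at these two points cross, we put the crossing at the very bottom. A crossing on top of a cup is a combination of dotted cups and bubbles, by (U4). So we may assume that the two strings are distinct and disjoint.

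Draw $D$ with straight chords in a disc, placing the points of $v$ on the lower arc, those of $w$ on the upper arc, and the two extra points at the far right. After attaching the cup, one string touches the far right and all of the others are straight. If the resulting matching has a cup or cap, then a horizontal line just above or just below the middle meets only propagating strings, so the diagram factors through a shorter word. Otherwise, we have a quiver Hecke diagram in which a black string is rightmost at the middle height. In both cases the image in $\cQ^S_d$ is zero.
\end{proof}

\subsection{Modules}
Let $P(v):=\cA(\br)(-,v)$. A \emph{lattice} is a module $M$ such that every $M(v)$ is a free $\OO$-module of finite rank. The kernel of a surjection of lattices is a lattice. A complex is \emph{perfect} if it is quasi-isomorphic to a bounded complex of finitely generated projectives.

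Concatenation on the left extends to right exact functors on modules, which we denote by the same letters. Thus $B_iP(v)=P(B_iv)$ and $aP(v)=P(av)$, and diagrams define natural transformations. The functor $a$ is left adjoint to the restriction $L\mapsto L(a\,-)$. If $v$ has leftmost region $\kappa$, then adjunction gives
\begin{equation}\label{adj}
M(B_iv)\cong q^{1+\varsigma_i-\kappa_i}(B_{\tau i}M)(v).
\end{equation}
Hence, $B_i$ is exact, and it is biadjoint to $B_{\tau i}$ up to shifts.

A functor $\Phi$ given by tensoring with a bimodule is \emph{equivariant} if it preserves iweights and comes with isomorphisms $\Phi B_i\cong B_i\Phi$ that are compatible with all 2-morphisms of $\UUi$. Its derived functor is $\LL\Phi$. A lattice $M$ is \emph{adapted} to $\Phi$ if $\LL\Phi(M)$ is a lattice in cohomological degree zero.

\section{Standard modules}\label{s4}

In this section, we describe the passage from a frame $\br$ to a frame $(\br,a)$. We find an upper bound for morphism spaces from diagrams, then show that it is attained generically. Put $\lambda:=\lambda(a)$. The symbol $N$ always denotes a finitely generated graded projective $\cH_d^\lambda$-module for some $d$, called its \emph{level}.

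\subsection{A filtration with three steps}
The \emph{level} of a word $B_\bi aw$ is the length of $\bi$. Take a matching in which exactly $c$ strings join a bottom point on the left of $a$ to a top point on the left of $a$. It has a reduced diagram in the \emph{normal form}
\begin{equation}\label{normal}
D^+\circ(h\,a\,g)\circ D^-.
\end{equation}
Here, $h$ is a permutation diagram on $c$ strings and $g$ is a diagram in $\cA(\br)$. The diagram $D^+$ creates the cups on the left of $a$ and moves strings across $a$ from right to left. The diagram $D^-$ is the mirror image of a diagram of that kind. In particular, \eqref{normal} factors through level $c$.

Let $\cA_{\ge d}$ be the quotient of $\cA(\br,a)$ by the words of level less than $d$. There is a functor $\cH^\lambda_d\otimes\cA(\br)\to\cA_{\ge d}$, which sends a dot of $\cH^\lambda_d$ to $x-z(a)$. This follows from (U2); the cyclotomic relation holds because a bigon with $a$ factors through level $d-1$. The functor is full, by \eqref{normal}. Denote restriction along it by $L\mapsto L|_d$. For an $\cA(\br)$-module $M$, let $\Delta(M,N)$ be the $\cA_{\geq d}$-module induced from $N\otimes M$. Then $\Delta(M,N(\varnothing))=aM$, and $\Delta(M,N(\bi))$ is the quotient of $B_\bi aM$ by the submodule generated in levels less than $d$.

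Let $\check E_i$ be the shift of $E_{\tau i}$ that induces $\check e_i$ on $V(\lambda)$.

\begin{lemma}\label{three}
Suppose that $M$ has iweight $\kappa$ and $N$ has weight $\nu$. Then $B_i\Delta(M,N)$ has a natural filtration whose sections, from bottom to top, are quotients of
\begin{equation}\label{sections}
q^{\kappa_{\tau i}}\Delta(M,\check E_iN),\qquad q^{-h_i(\nu)}\Delta(B_iM,N),\qquad\Delta(M,F_iN).
\end{equation}
\end{lemma}

\begin{proof}
Put $L:=B_i\Delta(M,N)$. By \eqref{adj}, it vanishes in levels less than $d-1$. Let $L_1\subseteq L_2$ be the submodules generated in levels $\le d-1$ and $\le d$.

The module $L|_{d-1}$ is a quotient of a shift of $E_{\tau i}N\otimes M$, by \eqref{adj} and fullness. This gives the first section, with the shift determined by \eqref{adj} and \eqref{rho}. For any $\cA_{\ge d+1}$-module $L'$, adjunction gives
\[
\Hom(L,L')=\Hom(N\otimes M,E_i(L'|_{d+1}))=\Hom(\Delta(M,F_iN),L').
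\]
Hence, $L/L_2\cong\Delta(M,F_iN)$.

For the middle section, we need a natural surjection $N\otimes B_iM\to(L/L_1)|_d$ of degree $h_i(\nu)$. It suffices to treat $M=P(w)$ and $N=N(\bi)$. We send the identity to the diagram $\gamma:B_\bi aB_iw\to B_iB_\bi aw$ that moves $B_i$ to the far left. This has the required degree, and it is natural in $w$.

A diagram \eqref{normal} from a word of level $d$ to $B_iB_\bi aw$ lies in $L_1$ if $c<d$. If $c=d$, then $D^-$ is the identity and $D^+$ moves a single string across $a$. Unless $D^+=\gamma$, it is obtained by applying $B_i$ to a morphism from a word of level $d-1$, so it is zero in $L$. This proves surjectivity. Finally, move a generator of $\cH_d^\lambda$ past $\gamma$ using (U2). Each error term either factors through a level less than $d$, or is a permutation diagram in which the string that crosses $a$ does not end at the far left. We have just seen that both kinds vanish in $L/L_1$. So the map is natural in $\bi$ too.
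\end{proof}

Let $v=B_\bi aw$, and apply Lemma~\ref{three} repeatedly, starting from $aP(w)$. We obtain the \emph{standard filtration} of $P(v)$. Its sections are quotients of modules $\Delta(P(w_t),N_t)$, where the shifts are absorbed into $N_t$. The top one is $\Delta(P(w),N(\bi))$, and the others have smaller level. Comparing \eqref{sections} with \eqref{coact} gives
\begin{equation}\label{total}
\textstyle\sum_t[w_t]\otimes[N_t]=[v].
\end{equation}

Suppose that each $M(w)$ is finitely generated over $\OO$, with minimal number of generators $m(w)$. Define integers $c(v;M,N)$ by
\begin{align*}
c(aw;M,N)&:=m(w)\dim\Hom(N(\varnothing),N),\\
c(B_iv;M,N)&:=c(v;M,E_iN)+c(v;B_{\tau i}M,N)+c(v;M,F_{\tau i}N).
\end{align*}
By \eqref{adj}, Lemma~\ref{three} and induction on the level of $v$,
\begin{equation}\label{upper}
\text{$\Delta(M,N)(v)$ is generated over $\OO$ by $c(v;M,N)$ elements.}
\end{equation}
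Induction on the frame now shows that morphism spaces in each $\cA(\br)$ are finitely generated over $\OO$. The same holds in $\cA$, since $\cA(v,w)$ is a finitely generated bimodule over the dots on $v$ and $w$.

\subsection{The generic fiber}
For a word $v$, let $v^\circ$ be obtained by moving all red letters to the right-hand end, keeping the black letters in order and the red letters in order.

\begin{lemma}\label{generic}
The following hold generically.
\begin{enumerate}
\item If $v,w$ have the same red letters, then $\dim\cA(v,w)=([v],[w])|_{q=1}$, where tensor factors are matched according to their red letters.
\item Each eigenvalue of the dot on a black letter is $\pm z(b)$ for some red letter $b$ to its right.
\item The crossing $v^\circ\to v$ is a split epimorphism. Hence, $\cA(\br)$ is Morita equivalent, by restriction, to the full subcategory of $\cA$ on all words whose frame is a permutation of $\br$.
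\item Composition $\cA(v,a)\times\cA(a,v)\to\cA(a,a)=\FF$ is a perfect pairing.
\end{enumerate}
\end{lemma}

\begin{proof}
We work over $\FF$, with the category of all words on a set $S$ of red letters, and with modules whose values are finite dimensional. Put $Z:=\{z(b)\mid b\in S\}$, which is disjoint from $-Z$.

Consider first $\cQ^S:=\bigoplus_d\cQ^S_d$. Since $Q_{i,j}(s,t)\ne0$ for $s\ne t$ and $i\neq j$, the quiver Hecke intertwiners between different eigenvalues are invertible. As usual, it follows that convolution identifies quiver Hecke modules with the tensor product, over $s\in\FF$, of the categories of modules on which every dot has the single eigenvalue $s$. By the shuffle lemma, a convolution vanishes on words ending in a black letter if and only if each factor does. So the factor at $s\notin Z$ is trivial. The factor at $z(b)$ is a module over the tensor product algebra with one red string, which is $\cH^{\lambda(b)}$ by \cite[Ch.~4]{Web1}. Thus $\cQ^S$ is Morita equivalent to $\bigotimes_{b\in S}\cH^{\lambda(b)}$. Under this equivalence, $E_i$ and $F_i$ become the direct sums of these functors on the factors, and adding a red letter on the left becomes tensoring with $N(\varnothing)$.

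Define the \emph{charge} of a tuple of eigenvalues of the black dots on a word to be the number of entries in $Z$ minus the number in $-Z$. Filter $\cA(v,w)$ by the number of crossings. In the associated graded bimodule, the dots at the two ends of a string are equal if it propagates, and are opposite otherwise. Hence, morphisms preserve charge, and every module is a direct sum of modules of pure charge.

Let $L\neq0$ have pure charge $d$. On the shortest words where $L$ is non-zero, it is a $\cQ^S$-module by Lemma~\ref{wall}. All eigenvalues there lie in $Z$, so these words have $d$ black letters. Therefore restriction is an exact faithful functor from modules of pure charge $d$ to $\cQ^S_d$-modules. It has a left adjoint, and the unit of the adjunction is invertible by Lemma~\ref{wall}. So it is an equivalence.

By \eqref{adj}, $B_iL$ is the sum of three modules of charges $d+1$, $d-1$ and $d$, on which the dot of $B_i$ has its eigenvalues in $Z$, in $-Z$, and outside $\pm Z$. The last is zero, because for parity reasons $L$ vanishes on words with $d+1$ black letters. This proves (2). The second corresponds to $E_{\tau i}$ by \eqref{adj}, and the first corresponds to $F_i$ by adjunction. Adding a red letter preserves charge, and by adjunction it corresponds to the same operation on $\cQ^S$-modules.

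It follows that $P(v)$ corresponds to a projective module over $\bigotimes_b\cH^{\lambda(b)}$ with class $[v]|_{q=1}$. This proves (1). Part (4) holds because, for $S=\{a\}$, the modules of charge $0$ form a semisimple block with simple object $P(a)$. Finally, the composite $v\to v^\circ\to v$ is a product of bigons with red strings, and these are invertible by (2). Since adjacent red letters commute up to isomorphism, (3) follows.
\end{proof}

\subsection{Exactness and the Grothendieck group}

\begin{theorem}\label{exact}
Each $P(v)$ is a lattice. The functor $\Delta(-,N)$ takes lattices to lattices and preserves short exact sequences of lattices. For a lattice $M$, we have $\Delta(M,N)|_d=N\otimes M$, and the sections in Lemma~\ref{three} are equal to the modules \eqref{sections}. Moreover, $\cA(\br,a)$ is Morita equivalent to its full subcategory on finitely many words.
\end{theorem}

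\begin{proof}
We use induction on the frame, starting from Lemma~\ref{wall}. A word of level $d>d(\lambda)$ is zero in $\cA_{\ge d}$, so it is a summand of a sum of shifted words of smaller level. With the induction hypothesis, this gives the last assertion. In particular, lattices are finitely generated.

By induction, \eqref{coact} and \eqref{rho}, we have $c(u;P(w),N)=([u],[w]\otimes[N])|_{q=1}$. For the standard filtration of $P(v)$, \eqref{total} and Lemma~\ref{generic}(1) then show that $\sum_tc(u;P(w_t),N_t)$ is the generic rank of $P(v)(u)$. By \eqref{upper} and (O1), each $\Delta(P(w_t),N_t)(u)$ is free of rank $c(u;P(w_t),N_t)$, and it maps isomorphically to its section. So $P(v)$ is a lattice. Taking top sections and then summands, we see that $\Delta(P,N)(u)$ is free of rank $c(u;P,N)$ for every finitely generated projective $P$.

For a lattice $M$, choose an exact sequence $0\to M'\to P\to M\to0$. The function $c(u;-,N)$ is additive on it, and $\Delta(-,N)$ is right exact. By \eqref{upper} and (O1) again, $\Delta(M,N)(u)$ is free of rank $c(u;M,N)$. All of the remaining assertions follow by comparing ranks.
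\end{proof}

For a frame $(a_1,\dots,a_m)$ and $0\le p\le m$, let $\cF_p$ be the class of modules that have a finite filtration whose sections are shifts of modules of the form
\begin{equation}\label{std}
\Delta(\cdots\Delta(P(w),N_{p+1})\cdots,N_m),\qquad\text{$w$ a word with frame $(a_1,\dots,a_p)$.}
\end{equation}
The \emph{standard modules} are the modules \eqref{std} with $p=0$. By Theorem~\ref{exact}, each $\cF_p$ is stable under the $B_i$, and $\cF_m\subseteq\cdots\subseteq\cF_0$. Each $\Delta(P,N)$ with $P$ projective is perfect, by induction on the level using standard filtrations. By exactness of $\Delta(-,N)$, every module in $\cF_0$ is a perfect lattice.

We say that a lattice or a perfect complex $L$ has \emph{class} $[L]\in V(\br)$ if $\rank_qL(v)=([v],[L])$ for all $v$. For complexes, $\rank_q$ means the Euler characteristic. Classes are unique since monomial vectors span.

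\begin{corollary}\label{K0}
We have $[P(v)]=[v]$, and $[\Delta(M,N)]=[M]\otimes[N]$ for any lattice $M$ that has a class. Taking classes identifies $\Q(q)\otimes K_0(\cA(\br))$ with $V(\br)$, so that $B_i$ acts as $b_i$. For perfect complexes, $\rank_q\RHom(L,L')=\langle[L],[L']\rangle$.
\end{corollary}

\begin{proof}
The formula for $\rank_q\Delta(M,N)(v)$ follows by induction on the level of $v$, comparing \eqref{adj} with \eqref{rho} and \eqref{sections} with \eqref{coact}. Then \eqref{total} gives $[P(v)]=[v]$. So taking classes is surjective. It is injective by dimension, since $K_0(\cA(\br,a))$ is a quotient of $K_0(\cA(\br))\otimes K_0(\cH^\lambda)$. The last formula holds for $L=P(v)$, and in general by sesquilinearity.
\end{proof}

\begin{corollary}\label{ext}
Let $M$ be a lattice and $N$ have level $d$.
\begin{enumerate}
\item For an $\cA_{\ge d}$-module $L$, we have
\[
\RHom_{\cA(\br,a)}(\Delta(M,N),L)\cong\RHom_{\cA(\br)}(M,\Hom_{\cH^\lambda}(N,L|_d)).
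\]
\item The derived tensor product of a module in $\cF_0$ with a left module in the mirror image of $\cF_0$ is a free $\OO$-module of finite rank in degree zero.
\end{enumerate}
\end{corollary}

\begin{proof}
For (1), use induction on $d$. In the standard filtration of $P(B_\bi aw)$, the sections below the top have level less than $d$, so $\RHom(-,L)$ kills them. This proves (1) for projective $M$, and the general case follows by taking a projective resolution.

The same argument gives $\Delta(M,N)\otimes^\LL L\cong M\otimes^\LL(N\otimes_{\cH^\lambda}L|_d)$ for a left $\cA_{\ge d}$-module $L$. Apply this or its mirror image to a standard module and a left standard module, starting from the one of smaller level. The result is zero if the levels differ. Otherwise, it is a finite sum of products of the same kind for the frame $\br$. So (2) follows by induction.
\end{proof}

\subsection{Extending functors across a red string}

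\begin{lemma}\label{acyclic}
Let $\Phi$ be right exact. Suppose for every $v$ that, when $\Phi$ is applied to the standard filtration of $P(v)$, each $\Phi\Delta(P(w_t),N_t)$ maps isomorphically to the corresponding section of the image filtration of $\Phi P(v)$. Then the higher derived functors of $\Phi$ vanish on $\Delta(P,N)$ for all projective $P$.
\end{lemma}

\begin{proof}
Let $L$ be the kernel of $P(B_\bi aw)\to\Delta(P(w),N(\bi))$. By induction on the level, the higher derived functors vanish on $L$. By hypothesis, $\Phi L\to\Phi P(B_\bi aw)$ is injective. Now use the long exact sequence and take summands.
\end{proof}

\begin{lemma}\label{extend}
Let $\Phi$ be an equivariant functor from $\cA(\br)$-modules to $\cA(\bs)$-modules that sends each $P(w)$ to a perfect lattice. There is an equivariant functor $\Phi^a$ from $\cA(\br,a)$-modules to $\cA(\bs,a)$-modules with $\Phi^a(B_\bi aM)=B_\bi a\Phi(M)$, compatibly with crossings of $a$ and black strings. This construction respects composition and equivariant isomorphisms. Moreover:
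\begin{enumerate}
\item If $M$ is adapted to $\Phi$, then $\LL\Phi^a(\Delta(M,N))\cong\Delta(\Phi M,N)$. In particular, $\LL\Phi^a$ induces $[\LL\Phi]\otimes1$ on Grothendieck groups.
\item If $\LL\Phi$ is an equivalence on perfect complexes, then so is $\LL\Phi^a$.
\end{enumerate}
\end{lemma}

\begin{proof}
By Lemma~\ref{wall}, $\cA(\br,a)$ is generated by the morphisms of $\cA(\br)$ placed on the right of $a$, together with black generators on the left of $a$ and crossings with $a$. The relations are those of $\cA(\br)$, local relations, and the interchange law. All of these hold for the modules $B_\bi a\Phi(P(w))$. This defines $\Phi^a$.

By \eqref{normal}, $\Delta(-,N(\bi))$ is the cokernel of a sum of natural transformations $B_\bj aB_{\bj'}\to B_\bi a$ given by diagrams. Hence, $\Phi^a\Delta(M,N)\cong\Delta(\Phi M,N)$. By Theorem~\ref{exact}, $\Phi^aP(B_\bi aw)=B_\bi a\Phi(P(w))$ has a filtration by the lattices $\Delta(\Phi P(w_t),N_t)$. Comparing ranks shows that the hypothesis of Lemma~\ref{acyclic} holds. This proves (1) for projective $M$. The general case follows from a projective resolution of $M$ and the exactness of $\Delta(-,N)$.

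For (2), consider the map
\[
\RHom(aP,\Delta(P',N))\longrightarrow\RHom(a\Phi P,\Delta(\Phi P',N))
\]
for projective $P,P'$. By Corollary~\ref{ext}(1), both sides vanish if $N$ has positive level. In level zero, it is the isomorphism induced by $\LL\Phi$. Using standard filtrations and then adjunction for the $B_i$, we deduce that $\LL\Phi^a$ is fully faithful. Its image contains every $aP$ and is stable under the $B_i$, so it is everything.
\end{proof}

\section{The braiding functors}\label{s5}

Let $\br$ be a frame of length $m$, and let $\sigma\in S_m$. Define $\cR_\sigma$, from $\cA(\br)$-modules to $\cA(\sigma\br)$-modules, by
\[
\cR_\sigma P(v):=\cA(-,v)|_{\cA(\sigma\br)}.
\]
It is equivariant by \eqref{adj}. We put $\cR_k:=\cR_{s_k}$. Until Subsection~\ref{special}, these symbols denote underived functors. By Lemma~\ref{generic}(3), each $\cR_\sigma$ is generically an equivalence, and the composition maps $\cR_\sigma\cR_{\sigma'}\to\cR_{\sigma\sigma'}$ are generically invertible.

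We need a second normal form. Any matching from a word $u$ to a word $aw$ has a reduced diagram of the form
\begin{equation}\label{normal2}
(a\,f)\circ g.
\end{equation}
Here, $g$ first closes the caps with both ends on the left of $a$. It then moves $a$ to the far left, crossing the remaining strings one at a time.

\begin{lemma}\label{cross}
Let $\cR=\cR_{m-1}$ pass from the frame $(\bs,b,a)$ to $(\bs,a,b)$. For an $\cA(\bs)$-lattice $M$ and a projective $\cH^{\lambda(b)}$-module $N$ of weight $\nu$,
\[
\LL\cR(a\Delta(M,N))\cong q^{(\lambda(a),\nu-\lambda(b))}\Delta(aM,N).
\]
\end{lemma}

\begin{proof}
In this proof, levels refer to $b$. Let $\bi$ have length $d$, and put $L:=\cR(a\Delta(P(w),N(\bi)))$. This is the quotient of $\cR P(aB_\bi bw)$ by the images of the morphisms $a\,f$, for $f$ starting at a word of level less than $d$.

Consider a matching with top boundary $aB_\bi bw$. Suppose that some point of $B_\bi$ is not joined to a bottom point on the left of $b$. In \eqref{normal2}, we may then take $f$ to factor through a level less than $d$, so the diagram is zero in $L$. In particular, $L$ is an $\cA_{\ge d}$-module. For any other matching, $a$ crosses $b$ and all of the strings ending in $B_\bi$, and we may draw these crossings last. Thus $L$ is generated by the crossing $\delta:B_\bi baw\to aB_\bi bw$.

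The element $\delta$ is natural in $w$. It is also natural in $\bi$: the color $a$ differs from all black colors, so the only error terms in (U2) contain cups, and these vanish in $L$. The degree of $\delta$ is $(\lambda(a),\lambda(b)-\nu)$. So we have a natural surjection
\[
q^{(\lambda(a),\nu-\lambda(b))}\Delta(aM,N)\twoheadrightarrow\cR(a\Delta(M,N)).
\]
Now apply $\cR\circ a$ to the standard filtration of $P(v)$. The sections of the result are quotients of shifts of the lattices $\Delta(aP(w_t),N_t)$. By \eqref{total} and Lemma~\ref{generic}(1), the ranks of these lattices add up to the generic rank of $\cR P(av)$. Hence, all of the surjections are isomorphisms. Lemma~\ref{acyclic} completes the proof for projective $M$, and the general case follows by resolving $M$.
\end{proof}

\begin{theorem}\label{typeA}
Let $\sigma,\sigma'\in S_m$.
\begin{enumerate}
\item If $\sigma$ fixes $m$, then $\cR_\sigma$ is the extension, in the sense of Lemma~\ref{extend}, of the corresponding functor for $m-1$ red strings.
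\item If $\sigma$ fixes $1,\dots,p$, then $\cR_\sigma P(v)$ lies in $\cF_p$. Its class is $\sR_\sigma[v]$.
\item Every module in $\cF_0$ is adapted to $\cR_\sigma$.
\item If $\ell(\sigma\sigma')=\ell(\sigma)+\ell(\sigma')$, then $\LL\cR_\sigma\circ\LL\cR_{\sigma'}\cong\LL\cR_{\sigma\sigma'}$.
\item If $\sigma=s_1\cdots s_{m-1}$ and $M\in\cF_0$, then $\cR_\sigma(aM)\in\cF_1$.
\end{enumerate}
\end{theorem}

\begin{proof}
We use induction on $m$. For (1), the natural map $a(\cR_\sigma P(w))\to\cR_\sigma P(aw)$ is surjective by \eqref{normal2}. It is generically invertible by Lemma~\ref{generic}(3), and its source is a lattice by induction. So it is an isomorphism.

By (1) and Lemmas~\ref{extend} and~\ref{cross}, for $k\le m$ and any lattice $M'$,
\begin{equation}\label{insert}
\begin{aligned}
&\LL\cR_k\cdots\LL\cR_{m-1}\big(a\,\Delta(\cdots\Delta(M',N_k)\cdots,N_{m-1})\big)\\
&\hspace{35mm}\cong\Delta(\cdots\Delta(aM',N_k)\cdots,N_{m-1})
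\end{aligned}
\end{equation}
up to a shift. Each intermediate step is a lattice, and the shift is the one given by \eqref{Rext}.

For (2), we may assume that $p<m$ and, by equivariance, that $v=aw$. Write $\sigma=s_k\cdots s_{m-1}\sigma_0$ with $\sigma_0\in S_{m-1}$, so $k>p$. Composition of diagrams gives a map
\[
\cR_k\cdots\cR_{m-1}\big(a\,\cR_{\sigma_0}P(w)\big)\longrightarrow\cR_\sigma P(aw).
\]
It is surjective by \eqref{normal2}, and it is generically invertible. By induction and \eqref{insert}, its source lies in $\cF_p$ and has class $\sR_\sigma[aw]$. So it is an isomorphism, which proves (2).

We have $(\cR_\sigma M)(u)=M\otimes_{\cA(\br)}\cA(u,-)$. Hence, (3) follows from the mirror image of (2) and Corollary~\ref{ext}(2). For (4), parts (2) and (3) show that $\LL\cR_\sigma\LL\cR_{\sigma'}P(v)$ is a lattice with the same class as $\cR_{\sigma\sigma'}P(v)$. The composition map between them is then an isomorphism by (O2). Finally, (5) follows from (4) and the case $k=1$ of \eqref{insert}.
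\end{proof}

\section{\texorpdfstring{The $K$-functor and the reflection equation}{The K-functor and the reflection equation}}\label{s6}

We now construct $\cK$, compute its conjugate by the long cycle, and deduce the theorems in the introduction.

\subsection{Lowest weight strings}
For a red letter $a$ of weight $\lambda$, define
\[
a^-M:=\Delta(M,N^-),
\]
where $N^-$ is as in Subsection~\ref{cyc}. This functor lifts $-\otimes\eta^-_\lambda$.

\begin{lemma}\label{low}
The functor $a^-$ is an equivalence from $\cA(\br)$-modules to $\cA_{\ge d(\lambda)}$-modules. The modules $B_\bi a^-P(w)$ have no higher extensions between them, and the spaces of homomorphisms between them are free over $\OO$. They generate the perfect derived category of $\cA(\br,a)$ as a thick subcategory.
\end{lemma}

\begin{proof}
As in the proof of Theorem~\ref{exact}, $\cA_{\ge d(\lambda)}$ is Morita equivalent to its subcategory of words of level $d(\lambda)$. By that theorem, this subcategory is $\cH^\lambda_{d(\lambda)}\otimes\cA(\br)$. The first assertion follows.

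For the second, adjunction reduces us to $\RHom(B_\bi a^-P,a^-P')$ with $P,P'$ projective. The first argument is filtered by modules $\Delta(P'',N)$ with $P''$ projective. By Corollary~\ref{ext}(1), such a section contributes $\Hom(N,N^-)\otimes\Hom(P'',P')$ in degree zero and nothing else.

For the last assertion, we show that the thick subcategory contains every $\Delta(P,N)$, by downward induction on the level. This is clear in level $d(\lambda)$. Suppose it is known in levels $\ge d$. The subcategory is stable under the $B_i$, so by \eqref{sections} it contains $\Delta(P,E_iN)$ for all $N$ of level $d$. The classes of the modules $E_iN$ span the part of $V(\lambda)$ of level $d-1$. Hence, every indecomposable projective of level $d-1$ is a summand of one of them, up to a shift.
\end{proof}

\subsection{Construction of the functor}
Put $T:=a^-P(\varnothing)$. This is an $\cA(a)$-module of iweight $w_0\lambda$, which equals $\lambda'$ in $X^\imath$.

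\begin{theorem}\label{K}
There is an equivariant functor $\cK$ from $\cA(a')$-modules to $\cA(a)$-modules with $\cK P(B_\bi a')=B_\bi T$. Its derived functor is an equivalence on perfect complexes, and it induces $\sK$.
\end{theorem}

\begin{proof}
Acting on $P(a')$ and on $T$ defines maps
\[
\cA(B_\bi a',B_\bj a')\xleftarrow{\ \pi\ }\OO\otimes\Hom_{\UUi}(B_\bi\one_{\lambda'},B_\bj\one_{\lambda'})\xrightarrow{\ \theta\ }\Hom(B_\bi T,B_\bj T).
\]
The map $\pi$ is surjective by Lemma~\ref{basis}, since no string in a reduced diagram crosses $a'$. We claim that $\theta$ is also surjective and has the same kernel. By adjunction, we may assume that $\bj=\varnothing$.

Suppose first that $\bi=\varnothing$, so both targets are $\OO$. Write $z:=z(a)$. On a word of level $d(\lambda)$, each $x-z$ acts nilpotently on $T$. Sliding the bubble series from the wall by (U3) therefore gives
\begin{align*}
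\theta(O_i(u))&=u^{\varsigma_i}(u-z)^{-h_i(w_0\lambda)}(u+z)^{h_{\tau i}(w_0\lambda)},\\
\pi(O_i(u))&=u^{\varsigma_i}(u+z)^{-h_i(\lambda')}(u-z)^{h_{\tau i}(\lambda')},
\end{align*}
where the second formula uses $z(a')=-z$. These agree, because $h_i(\lambda')=-h_{\tau i}(w_0\lambda)$. So $\pi=\theta$ on closed diagrams.

Now let $\bi$ be arbitrary, and suppose that $\theta(f)=0$. For every $g:\one_{\lambda'}\to B_\bi\one_{\lambda'}$, we get $\pi(f)\pi(g)=\theta(f)\theta(g)=0$. Hence, $\pi(f)=0$ by Lemma~\ref{generic}(4) and Theorem~\ref{exact}. This shows that $\cA(B_\bi a',a')$ is a quotient of the image of $\theta$.

The graded rank of $\cA(B_\bi a',a')$ is the coefficient of $\eta_{\lambda'}$ in $b_\bi\eta_{\lambda'}$. By the proof of Lemma~\ref{low}, the graded rank of $\Hom(B_\bi T,T)$ is obtained from the coefficient of $\eta^-_\lambda$ in $b_\bi\eta^-_\lambda$ by inverting $q$. These two are equal, as one sees by applying the map $\Omega$ of Lemma~\ref{omega}. Comparing dimensions in each degree proves the claim.

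We have shown that $B_\bi a'\mapsto B_\bi T$ is a fully faithful equivariant functor. By Lemma~\ref{low}, it induces an equivalence on perfect complexes. The induced map on Grothendieck groups commutes with the $b_i$ and sends $\eta_{\lambda'}$ to $\eta^-_\lambda$, so it is $\sK$.
\end{proof}

For longer frames, we define $\cK$ by repeated extension. Thus $\cK P(wa')=wT$, where the word $w$ acts as a functor. By Lemma~\ref{extend}, $\LL\cK$ is an equivalence that induces $\sK\otimes1$. The same lemma shows that
\begin{equation}\label{KF}
\text{modules in $\cF_1$ are adapted to $\cK$, and $\cK(\cF_1)\subseteq\cF_0$.}
\end{equation}

\begin{lemma}\label{commute}
For $k\ge2$, we have $\LL\cK\circ\LL\cR_k\cong\LL\cR_k\circ\LL\cK$.
\end{lemma}

\begin{proof}
By Theorem~\ref{typeA} and \eqref{KF}, the two composites send $P(v)$ to lattices with the same class.

The construction in Lemma~\ref{extend} still works if the adjoined red strings are allowed to cross each other, by Lemma~\ref{wall}. So $wa'\mapsto wT$ is a functor on the category of all words whose rightmost red letter is $a'$, with values in modules over the analogous category for $a$. Applying it to the diagrams that make up $\cR_kP(v)$ gives an equivariant natural map $\cK\cR_kP(v)\to\cR_k\cK P(v)$. This map is defined and natural for $v$ in any of the allowed frames, where $\cR_k$ means restriction to the fixed target frame. It is the identity when $v$ already has that frame. By Lemma~\ref{generic}(3), it is generically invertible for all $v$. Now apply (O2).
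\end{proof}

\subsection{Carrying a string to the wall and back}
Let $\br$ have length $m-1$. Define $\cG:=\cR^{\mathrm{out}}\circ\cK\circ\cR^{\mathrm{in}}$, where the three functors pass through the frames
\[
(\br,a')\xrightarrow{\ \cR^{\mathrm{in}}\ }(a',\br)\xrightarrow{\ \cK\ }(a,\br)\xrightarrow{\ \cR^{\mathrm{out}}\ }(\br,a).
\]
For $M\in\cF_0$, the module $a'M$ and its successive images are adapted to the three functors, by Theorem~\ref{typeA}(3),(5) and \eqref{KF}. In particular,
\begin{equation}\label{JM}
\LL\cG\cong\LL\cR_{m-1}\cdots\LL\cR_1\,\LL\cK\,\LL\cR_1\cdots\LL\cR_{m-1}.
\end{equation}
Put $\lambda:=\lambda(a)$, and let $\Lambda$ be the sum of the weights of the letters in $\br$. By \eqref{Rext}, the induced map on Grothendieck groups satisfies
\begin{equation}\label{Gclass}
y\otimes\eta_{\lambda'}\mapsto q^{(\wt y-\Lambda,\lambda'+w_0\lambda)-(\Lambda,\lambda-w_0\lambda)}\,y\otimes\eta^-_\lambda.
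\end{equation}
For a word $w$ with frame $\br$, let $\alpha(w)$ be the sum of the simple roots of its black letters, and set
\[
D(w):=(\alpha(w),\lambda'+w_0\lambda)+(\Lambda,\lambda-w_0\lambda).
\]

\begin{theorem}\label{bounce}
We have $\cG(a'P(w))\cong q^{-D(w)}a^-P(w)$.
\end{theorem}

\begin{proof}
The weights occurring in $[w]$ lie in $\Lambda-\alpha(w)+(1+\tau)X$, and $(1+\tau)X$ is orthogonal to $\lambda'+w_0\lambda=(1-\tau)w_0\lambda$. By \eqref{Gclass}, the lattice $L:=\cG(a'P(w))$ therefore has class $q^{-D(w)}[w]\otimes\eta^-_\lambda$. In particular, $L$ vanishes in levels less than $d(\lambda)$.

Choose $\bi$ of length $d(\lambda)$ with $N(\bi)\ne0$. Then $N(\bi)\cong(N^-)^{\oplus f}$ for some $0\neq f\in\N[q,q^{-1}]$. Put $\beta:=B_\bi a$, so there is a surjection $P(\beta)\to T^{\oplus f}$. Let $\chi:\beta w\to w\beta$ be the diagram that moves the letters of $w$ across $\beta$ one at a time, and let $\chi':wa'\to a'w$ be the crossing. These define a composite
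\begin{align*}
\xi:P(\beta w)\xrightarrow{\ \chi\ }\cR^{\mathrm{out}}P(w\beta)&\twoheadrightarrow\cR^{\mathrm{out}}(wT)^{\oplus f}\\
&=\cR^{\mathrm{out}}\cK P(wa')^{\oplus f}\xrightarrow{\ \chi'\ }L^{\oplus f}.
\end{align*}
A black letter $B_j$ of $w$ contributes $h_j(w_0\lambda)$ to the degree of $\chi$ and $h_j(\lambda')$ to the degree of $\chi'$. A red letter $b$ of $w$ contributes $(\lambda(b),\lambda-w_0\lambda)$. So $\xi$ has degree $D(w)$. It factors through $\Delta(P(w),N(\bi))\cong(a^-P(w))^{\oplus f}$. By (O2) and the Krull--Schmidt theorem, it suffices to prove that $\xi$ is generically surjective.

We now work generically, and use Lemma~\ref{generic}(3) to suppress $\cR^{\mathrm{in}}$ and $\cR^{\mathrm{out}}$. Put $z:=z(a)$. Let $\varepsilon$ be the idempotent on $w\beta$ that projects to the generalized eigenspaces where all dots of $\beta$ have eigenvalue $z$ and no dot of $w$ has eigenvalue $\pm z$. Define $\varepsilon'$ on $\beta w$ in the same way.

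By Lemma~\ref{generic}(2), no dot of $w$ has eigenvalue $\pm z$ on $a'w$. Hence, $\chi'$ is a split epimorphism, and it kills the eigenspaces where such an eigenvalue occurs. Also, each dot of $\beta$ acts on $T^{\oplus f}$ with the single eigenvalue $z$. So the map $P(w\beta)\to L^{\oplus f}$ is surjective and kills the image of $1-\varepsilon$. It remains to show that $\varepsilon\chi\varepsilon'$ is invertible.

Consider two adjacent strings with eigenvalues $(s,t)$, where $s+t\ne0$. Caps vanish on this eigenspace, so by (U2) the quiver Hecke relations hold on it. Therefore the crossing maps it into the sum of the $(t,s)$- and $(s,t)$-eigenspaces, and the $(t,s)$-component is invertible if $s\ne t$.

Starting in the image of $\varepsilon'$, follow a letter of $w$ as it moves leftwards across $\beta$. At each crossing, it meets a string with eigenvalue $z$. If it ever fails to carry its own eigenvalue across, then it is black and acquires the eigenvalue $z$, which it keeps until it leaves $\beta$. It takes part in no later crossing, so this term is killed by $\varepsilon$. Thus $\varepsilon\chi\varepsilon'$ is the product of the components that interchange eigenvalues at every crossing, and these are invertible.
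\end{proof}

\begin{corollary}\label{equiv}
The functors $\LL\cG$ and $\LL\cR_k$ are equivalences on perfect complexes.
\end{corollary}

\begin{proof}
By Theorem~\ref{bounce} and Lemma~\ref{low}, the modules $\cG P(v)$ generate and have no higher extensions. Consider the map
\[
\cA(v,v')\longrightarrow\Hom(\cG P(v),\cG P(v'))
\]
of free $\OO$-modules. It is generically injective, because each factor of \eqref{JM} is generically an equivalence. Each factor also preserves $\langle\cdot,\cdot\rangle$: this holds for $\cR_k$ by Lemma~\ref{isometry}, and for $\cK$ because $\LL\cK$ is an equivalence. By Corollary~\ref{K0}, the two graded ranks agree. So the map is an isomorphism by (O2), and $\LL\cG$ is an equivalence.

For any frame of length $m$, the functor $\LL\cR_{m-1}$ starting there is the first factor of one instance of \eqref{JM} and the last factor of another. Hence, it has both a left and a right inverse. For $k<m-1$, use Theorem~\ref{typeA}(1) and Lemma~\ref{extend}(2).
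\end{proof}

\begin{corollary}\label{onto}
For every $\cA(\br)$-module $M$, the functor $\cG$ takes the crossing $c:B_ia'M\to a'B_iM$ to a surjection.
\end{corollary}

\begin{proof}
By right exactness, we may assume that $M=P(w)$. We ignore shifts. In level zero, Theorem~\ref{exact} says that the crossing $a'B_iw\to B_ia'w$ induces a bijection $\cA(a'u,a'B_iw)\to\cA(a'u,B_ia'w)$. The mirror image says that $c$ induces a bijection on $\Hom(-,a'P(u))$ for all $u$. By Corollary~\ref{equiv} and Theorem~\ref{bounce}, $\cG(c)$ induces a bijection on $\Hom(-,a^-P(u))$ for all $u$.

The source of $\cG(c)$ is isomorphic to $B_ia^-P(w)$, and the target to $a^-P(B_iw)$. The target vanishes in levels less than $d(\lambda)$. By \eqref{sections}, $\cG(c)$ therefore factors through the quotient $a^-P(B_iw)$ of its source. The induced endomorphism of $a^-P(B_iw)$ still gives a bijection on each $\Hom(-,a^-P(u))$. By Yoneda's lemma, it is an isomorphism.
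\end{proof}

\subsection{The reflection equation}

\begin{theorem}\label{reflection}
There is an equivariant isomorphism
\[
\LL\cK\,\LL\cR_1\,\LL\cK\,\LL\cR_1\cong\LL\cR_1\,\LL\cK\,\LL\cR_1\,\LL\cK.
\]
\end{theorem}

\begin{proof}
By Lemma~\ref{extend} and Theorem~\ref{typeA}(1), it suffices to treat two red strings. We must compare $\Phi:=\cK\cG$ and $\Psi:=\cG\cK$, which pass from the frame $(a',b')$ to $(a,b)$.

By Theorem~\ref{bounce}, $\cG P(v)$ lies in $\cF_1$, so it is adapted to $\cK$. Also $\cK P(B_\bi b'w)=B_\bi b'\cK P(w)$ is adapted to $\cG$, since $\cK P(w)\in\cF_0$. Hence, the two sides of the theorem are $\LL\Phi$ and $\LL\Psi$, and all $\Phi P(v)$ and $\Psi P(v)$ are lattices. We construct an isomorphism $\Phi\cong\Psi$ in three steps.

\emph{Step 1: the word $b'a'$.} Put $\lambda:=\lambda(a)$ and $\mu:=\lambda(b)$. By \eqref{Gclass}, the classes of $\Phi P(b'a')$ and $\Psi P(b'a')$ are $\eta^-_\lambda\otimes\eta^-_\mu$ multiplied by
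\[
q^{(\lambda',\,w_0\mu-\mu)}\qquad\text{and}\qquad q^{(w_0\lambda-\lambda,\,\mu')},
\]
respectively. The exponents have the same value $e$, because $-\tau w_0$ is an isometric involution commuting with $w_0$. A lattice with this class vanishes in levels less than $d(\mu)$. By Lemma~\ref{low}, it is $b^-M$ for a lattice $M$ of class $q^e\eta^-_\lambda$. For the same reason, $M\cong q^ea^-P(\varnothing)$. So $\Phi P(b'a')\cong\Psi P(b'a')$.

\emph{Step 2: the words $B_\bi b'a'$.} By Lemma~\ref{basis}, every morphism between such words is an $\OO$-linear combination of 2-morphisms of $\UUi$ placed on the left of $b'a'$. By equivariance, the isomorphism of Step 1 extends to a natural isomorphism $\varphi$ on these words. By Lemma~\ref{generic}(3), $\varphi$ extends uniquely to a generic isomorphism on all words. This extension is equivariant, by uniqueness.

\emph{Step 3: all words.} Let $v=B_\bi b'B_\bj a'$. The crossing $v^\circ\to v$ is a composite of morphisms obtained by applying black letters to the crossings $c:B_ib'w\to b'B_iw$. The map $\Phi(c)=\cK(\cG(c))$ is surjective, by Corollary~\ref{onto} and the right exactness of $\cK$. By construction, $\cK(c)$ is the crossing for the module $\cK P(w)$. So $\Psi(c)$ is surjective too, again by Corollary~\ref{onto}.

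Thus, inside their generic fibers, the lattices $\Phi P(v)$ and $\Psi P(v)$ are the images of $\Phi P(v^\circ)$ and $\Psi P(v^\circ)$. Since $\varphi$ is natural and identifies the latter pair, it identifies the former pair. Hence, $\varphi$ restricts to an isomorphism $\Phi\cong\Psi$ of degree zero.
\end{proof}

\subsection{Specialization and Ringel duality}\label{special}
Let $\br$ be a frame with weights $\bla$. By Theorem~\ref{exact}, a finite sum of modules $P(v)$ is a projective generator for $\cA(\br)$. Its endomorphism algebra is free of finite rank over $\OO$. We define $A(\bla)$ to be the specialization of this algebra at $z_1=\cdots=z_n=0$. By Definition~\ref{defA}, it depends only on $\bla$, up to graded Morita equivalence.

All of the bimodules and standard modules above are free over $\OO$. Moreover, derived tensor products, and $\RHom$ out of perfect complexes, commute with $-\otimes^\LL_\OO\kk$. So the filtrations, equivalences and isomorphisms that we have constructed all specialize, and the proof of Corollary~\ref{K0} applies to $A(\bla)$. The specialized bimodules are tilting bimodules, so they give equivalences of bounded derived categories \cite{Ric}. These are the functors denoted $\cK$ and $\cR_k$ in the introduction.

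\begin{proof}[Proof of Theorems~\ref{A} and~\ref{B}]
Theorem~\ref{A} follows from Corollaries~\ref{K0} and~\ref{equiv}, Theorems~\ref{typeA}(2) and~\ref{K}, and Lemma~\ref{extend}. Theorem~\ref{B} follows from Theorem~\ref{reflection}, Lemma~\ref{commute} and Theorem~\ref{typeA}(4).
\end{proof}

\begin{proof}[Proof of Theorem~\ref{C}]
Define $\mathcal W_m$, from the frame $(a_1',\dots,a_m')$ to $(a_1,\dots,a_m)$, by $\mathcal W_1:=\cK$ and $\mathcal W_m:=(\mathcal W_{m-1})^{a_m}\circ\cG$. For a word $v$, let $T(v)$ be the module obtained by replacing each red letter $a'$ of $v$ by the functor $a^-$, then applying the result to $P(\varnothing)$.

By induction, Theorem~\ref{bounce} and Lemma~\ref{extend}(1), the module $\cG P(v)$ is adapted to $(\mathcal W_{m-1})^{a_m}$, and $\mathcal W_mP(v)$ is a shift of $T(v)$. By \eqref{JM}, $\LL\mathcal W_m$ is the product of the generators along a reduced word for the longest element of type $\mathrm B_m$. In particular, it is an equivalence.

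Clearly $T(v)\in\cF_0$. We claim that $\RHom(M,T(v))$ is a free $\OO$-module in degree zero for all $M\in\cF_0$. This property of $T(v)$ is preserved by $B_i$, using adjunction and the stability of $\cF_0$. It is preserved by $a^-$, using Corollary~\ref{ext}(1). So the claim follows by induction on the length of $v$.

After specialization, the $T(v)$ are therefore tilting modules. They generate the perfect derived category, and the homomorphisms between them are those between the projective modules for $A(\lambda_1',\dots,\lambda_n')$. Any other tilting module is perfect and has no higher extensions with the $T(v)$ in either direction. It then corresponds to a projective module under $\LL\mathcal W_n$, so it is a summand of a sum of shifts of the $T(v)$. This completes the proof.
\end{proof}

\end{document}
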